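# A proof of the Hellerstein–Shen–Williamson conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the 1984 conjecture of Hellerstein, Shen and Williamson on real meromorphic functions $f$ for which $f$, $f'$ and $f''$ have only real zeros. Our classification needs no hypothesis on $f'$. We also prove that a real transcendental meromorphic function $f$ is entire if $f$ and $f^{(k)}$ have only real zeros for a single $k\ge3$. The starting point is the argument of Eremenko, Kulikov and Sodin that turns normality into bounded type in a half-plane.

## 1. Introduction

Write $f^*(z)=\overline{f(\bar z)}$. A meromorphic function in $\mathbb C$ is *real* if $f=f^*$. Wiman conjectured that a real entire $f$ belongs to the Laguerre–Pólya class if $f$ and $f''$ have only real zeros. This was proved in [LO, SS, BEL]. The version with $f^{(k)}$, $k\ge 3$, in place of $f''$ was proved in [EH, L1]. For functions with poles, the following was proposed in [HSW]; see [L6, Conjecture 1.1].

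**Conjecture (Hellerstein, Shen and Williamson).** *Let $f$ be a real transcendental meromorphic function with at least one pole. Suppose that all zeros and poles of $f,f',f''$ are real and that all poles of $f$ are simple. Then $f(z)=C\tan(az+b)+Dz+E$ with real constants.*

### Previous results

The conjecture was known under each of the following additional hypotheses (see the accounts in [L5, L6]):

* $f'$ omits a finite value (Hellerstein–Shen–Williamson, Hinkkanen–Rossi, Nicks, Langley and others; see [HSW, HR, N, L2, L3]);
* $f$ has infinitely many poles and $f''/f'$ has finitely many zeros [L4];
* $f$ has infinitely many zeros and poles, all simple and interlaced [L4, L5];
* $f$ has infinite order, and its zeros or its poles have finite exponent of convergence [L5];
* $f$ has finite order, infinitely many poles and finitely many zeros (see [L5]);
* $f''/f$ has no zeros [L6].

For higher derivatives, Hinkkanen [H] proved that a transcendental meromorphic function is entire if it and *all* its derivatives have only real zeros. Langley obtained results on a single higher derivative for special classes: functions of finite order whose derivative has finitely many zeros [L2], reciprocals of entire functions [L3], and functions preserving the upper half-plane [L4].

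### New results

A *sector* is a set $\delta\le\arg z\le\pi-\delta$ with $\delta>0$. "In sectors" means as $z=x+iy\to\infty$, uniformly in each sector. None of our theorems has a growth hypothesis.

**Theorem 1.** *Let $f$ be a real transcendental meromorphic function with at least one pole, and with all poles real and simple. Suppose that $f$ has finitely many non-real zeros and $f''$ has only real zeros. Then*
$$f(z)=C\tan(az+b)+Dz+E\qquad\text{or}\qquad f(z)=C(az+b)\cot(az+b)+Dz+E,$$
*with real constants and $aC\neq0$. In the second case $f'$ has infinitely many non-real zeros. In particular, the conjecture is true.*

The second family does occur: Langley [L5] observed that $(z\cot z)''$ has only real zeros.

The next theorem assumes nothing about the location or multiplicity of the poles.

**Theorem 2.** *Let $f$ be a real transcendental meromorphic function and let $k\ge3$. If $f$ and $f^{(k)}$ have finitely many non-real zeros, then $f$ has finitely many poles. If moreover $f^{(k)}$ has only real zeros, then $f$ is entire.*

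Together with [EH, L1], this shows that a real transcendental meromorphic $f$ belongs to the Laguerre–Pólya class whenever $f$ and one derivative of order at least three have only real zeros.

**Theorem 3.** *Let $f$ be a real meromorphic function with infinitely many poles, such that $f$ and $f''$ have finitely many non-real zeros. Then there are $\tau>0$ and a polynomial $\ell\ne\ell^*$ of degree at most one such that $\log|f-\ell|=-\tau y+o(|z|)$ in sectors. If all but finitely many poles are real and simple, then*
$$f=\frac{\ell-\ell^*Re^{i\tau z}}{1-Re^{i\tau z}},\tag{1}$$
*where $R$ is rational and $|R|=1$ on $\mathbb R$.*

### Method

Eremenko, Kulikov and Sodin [EKS, Theorem 1(a)] use Montel's theorem to obtain the Lehto–Virtanen bound for the spherical derivative, and insert it into the Ahlfors–Shimizu characteristic. This gives bounded type once a collar is removed from the domain. The characteristic is controlled by the logarithmic integral of the collar's width.

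We apply their argument to $f'/f$, with a collar of constant width and with the following theorem in place of Montel's.

**Theorem A (Bergweiler and Langley [BL]).** *Let $k\geq2$, and let $\mathcal F$ be a family of meromorphic functions in a domain such that $f$ and $f^{(k)}$ have no zeros there for each $f\in\mathcal F$. Then $\{f'/f:f\in\mathcal F\}$ is normal.*

Bounded type replaces the estimate for the Tsuji characteristic that has been customary since [LO]. It gives exact exponential asymptotics (Sections 3 and 4).

We then study preimages of half-planes, as in [SS, BEL], but for primitives of $Pf^{(k)}$ with $P$ a polynomial. An argument modelled on Ahlfors' Schwarz lemma controls these preimages (Section 5). A monotonicity property of pairs of primitives then controls the poles (Sections 6 and 7). This last step was suggested by Klein's formula for the real inflection points of a plane curve.

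## 2. Preliminaries

From now on $C$ denotes positive constants that may change. Put
$$\mathbb H_c=\{y>c\},\qquad \mathbb H=\mathbb H_0,\qquad \omega(z)=|z|+1/|y|.$$
A meromorphic function $\Phi$ is *moderate* if $\log^+|\Phi|\le C\omega^C$ in $\mathbb H$ outside a compact subset of $\mathbb H$. Rational functions are moderate, as are sums and products of moderate functions.

**Lemma 4.**

(a) *Let $U\ge0$ be continuous and subharmonic in $\mathbb C$, with $U\le C\omega^C$. Then $U=O(|z|^C)$. If also $U=0$ for $y\le0$ and $U=o(|z|)$ in sectors, then $U\equiv0$.*

(b) *Let $\Phi$ be real meromorphic and moderate, with finitely many poles. If $\Phi=O(|z|^m)$ in sectors for some fixed $m$, then $\Phi$ is rational.*

*Proof.* (a) The first assertion is a simple case of the Levinson–Sjöberg theorem. For $r\ge1$, the function $u(w)=r^{-C}U(rw)$ satisfies $u\le C_1|\operatorname{Im}w|^{-C}$ on $|w|\le2$, with $C_1$ independent of $r$.

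Let $w_0$, with $|w_0|<2$, maximize $(2-|w|)^Cu(w)$, and put $d=2-|w_0|$. On the disc $|w-w_0|\le d/2$ we have $u\le2^Cu(w_0)$. The strip $|\operatorname{Im}w|<\eta d$ occupies a fraction less than $3\eta$ of this disc. With $\eta=2^{-C}/6$, the mean value inequality gives
$$u(w_0)\le \tfrac12u(w_0)+C_1(\eta d)^{-C}.$$
So $u$ is bounded on $|w|\le1$, independently of $r$.

For the second assertion, take a small $\delta<\pi/C$ and any $\varepsilon>0$. The function $U-\varepsilon y$ is bounded above in $\delta\le\arg z\le\pi-\delta$ and vanishes on $\mathbb R$. By the Phragmén–Lindelöf principle it is bounded above in the two remaining angles. Hence it is non-positive in $\mathbb H$. Let $\varepsilon\to0$.

(b) After multiplying by a real polynomial we may assume that $\Phi$ is entire. By (a), applied to $\log^+|\Phi|$, it has finite order. The Phragmén–Lindelöf principle in small angles about the real axis shows that it has polynomial growth. ∎

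We recall a construction of Levin and Ostrovskii [LO; Le, Ch. VII]. Let $[p_n,a_n]$ be disjoint real intervals with no finite accumulation point. Put
$$\psi(z)=\prod_n\lambda_n\frac{z-a_n}{z-p_n},$$
where $\lambda_n=p_n/a_n$ if $0\notin[p_n,a_n]$, and $\lambda_n=1$ otherwise. We call $\psi$ an *interlacing product*. It is real meromorphic, and unless the product is empty it maps $\mathbb H$ into itself. By Schwarz's lemma,
$$|\psi|^{\pm1}\le C(1+|z|)^2/y,\qquad |\psi'/\psi|\le 1/y\qquad\text{in }\mathbb H.\tag{2}$$

Call a real meromorphic function $\Phi$ *separated* if all but finitely many of its poles are real and simple, and all but finitely many pairs of consecutive real poles have a zero between them. Then there is an interlacing product $\psi$ such that $\Phi/\psi$ has finitely many poles. We take $\psi=1$ if $\Phi$ has finitely many poles.

**Standing assumptions.** In the rest of the paper $f$ is real, transcendental and meromorphic, $k\ge2$, and $f$ and $f^{(k)}$ have finitely many non-real zeros. We write $L=f'/f$ and $M_j=f^{(j)}/f$, so that
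$$M_{j+1}=M_j'+LM_j.\tag{3}$$

## 3. From normality to bounded type

A function has *bounded type* in a domain if it is a quotient of bounded holomorphic functions there.

**Proposition 5.** *The functions $M_1,\dots,M_k$ have bounded type in $\mathbb H_1$. The functions $f^{(j)}/f^{(k)}$, $0\le j<k$, are moderate. If $f$ has finitely many non-real poles, then $L$ is moderate.*

*Proof.* For $z\in\mathbb H$ outside a compact set, the function $w\mapsto f(z+yw)$ and its $k$-th derivative have no zeros in $|w|<1/2$. Its logarithmic derivative is $yL(z+yw)$. Theorem A and Marty's criterion give
$$\frac{y^2|L'|}{1+y^2|L|^2}\le C.$$
By continuity this holds throughout $\mathbb H$.

Put $s=y^2|L|^2$ and $v=\log(1+s)$. Away from the zeros and poles of $L$ we have $\Delta\log s=-2/y^2<0$. Therefore
$$\Delta v\le\frac{s\,|\nabla\log s|^2}{(1+s)^2}\le\frac{8s}{(1+s)^2}\left(\frac1{y^2}+\left|\frac{L'}{L}\right|^2\right)\le\frac K{y^2}$$
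for a constant $K$. Hence, for $0<\varepsilon\le1/2$, the function
$$u_\varepsilon=\frac v2+\frac K2\log\frac y\varepsilon+\log\frac1\varepsilon$$
is a superharmonic majorant of $\log^+|L|$ in $\mathbb H_\varepsilon$. This is the estimate of [EKS] in potential-theoretic form.

Fix $z_0\in\mathbb H_2$ where $f$ and $f^{(k)}$ are finite and non-zero. Then $u_\varepsilon(z_0)\le C\log(1/\varepsilon)$. By the Riesz decomposition, the poles of $L$ in $\mathbb H_\varepsilon$ are the zeros of a Blaschke product $b$, and $u_\varepsilon+\log|b|$ is non-negative and superharmonic. So there is a harmonic function $h$ with
$$\log^+|bL|\le h\le u_\varepsilon+\log|b|.$$
Let $\tilde h$ be a harmonic conjugate of $h$, and put $Q=be^{-h-i\tilde h}$ and $N=LQ$. Then $|N|,|Q|\le1$ in $\mathbb H_\varepsilon$, and $|Q(z_0)|\ge\varepsilon^C$.

By (3), $M_j=N_j/Q^j$, where $N_0=1$ and $N_{j+1}=N_j'Q-jN_jQ'+NN_j$. Cauchy's estimates give $|N_j|\le C\varepsilon^{-j}$ in $\mathbb H_{2\varepsilon}$. Taking $\varepsilon=1/2$ proves the first assertion.

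The function $\Phi=f^{(j)}/f^{(k)}=N_jQ^{k-j}/N_k$ has finitely many poles in $\mathbb H$. Choose a finite Blaschke product $\beta$ of $\mathbb H$ such that $\beta\Phi$ is holomorphic. Since $N_k(z_0)=M_k(z_0)Q(z_0)^k$, we can write
$$\beta\Phi=Q_1/Q_2\quad\text{in }\mathbb H_{2\varepsilon},\qquad |Q_1|,|Q_2|\le1,\qquad |Q_2(z_0)|\ge\varepsilon^C.$$
After cancelling the Blaschke factor of $Q_2$, we may assume that $Q_2$ has no zeros. Given $z\in\mathbb H$, take $\varepsilon=\min(y,1)/4$. Harnack's inequality gives
$$\log|\beta\Phi(z)|\le-\log|Q_2(z)|\le C\,\frac{(1+|z|)^2}{y}\log\frac1\varepsilon .$$
Thus $\Phi$ is moderate. The same argument applies to $L=N/Q$ if $L$ has finitely many poles in $\mathbb H$. ∎

## 4. Behaviour in sectors

A function $\Phi\not\equiv0$ of bounded type in some $\mathbb H_c$ has a *mean type* $\operatorname{mt}\Phi\in\mathbb R$, for which
$$r^{-1}\log|\Phi(rw)|\to(\operatorname{mt}\Phi)\operatorname{Im}w\quad\text{in }L^1_{\rm loc}(\mathbb H),\qquad r\to\infty.\tag{4}$$
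If $\Phi$ is bounded, then $|\Phi|\le Ce^{(\operatorname{mt}\Phi)y}$. These are standard consequences of Nevanlinna's factorization [dB, §§9–10].

It follows that mean type is additive on products. The mean type of a sum is at most the larger of the two mean types, with equality if they differ. Cauchy's estimate, applied to a bounded numerator and denominator, gives $\operatorname{mt}\Phi'\le\operatorname{mt}\Phi$. Here $\operatorname{mt}0=-\infty$.

**Proposition 6.** *One of the following holds.*

**(I)** *For $0\le j<k$, we have $\log^+|f^{(j)}/f^{(k)}|=o(|z|)$ in sectors.*

**(II)** *There are $\tau>0$ and a polynomial $\ell\not\equiv0$ of degree less than $k$ such that $g=f-\ell$ has finitely many zeros and poles in each sector, and*
$$g^{(j)}/g\to(i\tau)^j\quad\text{in sectors},\qquad 1\le j\le k.$$
*In particular, $\log g=i\tau z+o(|z|)$ in sectors.*

*Proof.* If $\operatorname{mt}L>0$, then (3) gives $\operatorname{mt}M_j=j\operatorname{mt}L$. Otherwise (3) gives $\operatorname{mt}M_j\le0$ for all $j$. So if $\operatorname{mt}M_k\ge0$, then $\operatorname{mt}(M_j/M_k)\le0$ for $j<k$. These quotients have finitely many poles in $\mathbb H$, so (4) and the mean value inequality give (I).

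Suppose now that $\operatorname{mt}M_k=-\tau<0$.

*Step 1: each sector contains finitely many poles of $f$.* Otherwise there are poles $p_n$ with $r_n=|p_n|\to\infty$ and $p_n/r_n\to w_0\in\mathbb H$. Put $f_n(w)=f(r_nw)$. By (4), $f_n^{(k)}/f_n\to0$ locally in measure. By Theorem A we may assume that $f_n'/f_n$ converges in $\mathbb H$, locally uniformly in the spherical metric, to a limit $\Lambda$.

If $\Lambda\equiv\infty$, then $H_n=f_n/f_n'\to0$. The functions $K_j=H_n^jf_n^{(j)}/f_n$ satisfy
$$K_1=1,\qquad K_{j+1}=K_j+H_nK_j'-jH_n'K_j.$$
So $K_k\to1$ and $f_n^{(k)}/f_n\to\infty$, a contradiction.

Thus $\Lambda$ is meromorphic. On a disc free of its poles write $\Lambda=\phi'/\phi$. Then $\phi^{(k)}=0$, so $\Lambda$ is the logarithmic derivative of a polynomial and has no negative residues. But the integral of $f_n'/(2\pi if_n)$ over a small circle about $w_0$ is at most $-1$ for large $n$. This is again a contradiction.

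*Step 2: asymptotics.* Now $M_k$ has finitely many zeros and poles in each sector. So the convergence in (4) for $M_k$ is locally uniform, together with derivatives. Thus $M_k$ decays exponentially and $M_k'/M_k\to i\tau$ in sectors.

Since $f^{(k)}=M_kf$, the vector $X=(z^jf^{(j)})_{0\le j<k}$ satisfies $|X'|\le C|X|/|z|$ far out in each sector. By Gronwall's inequality $f$ grows at most polynomially there, so $f^{(k)}$ decays exponentially. Integrating $k$ times along vertical lines from infinity gives $f=\ell+g$, where $\deg\ell<k$ and $g$ decays exponentially in sectors.

If $\ell\equiv0$, the same integration gives $\sup_{y\ge y_0}|f(iy)|\le\frac12\sup_{y\ge y_0}|f(iy)|$ for large $y_0$, which is impossible. Hence $f\sim\ell$ and $L\to0$ in sectors, and
$$f^{(k+1)}/f^{(k)}=M_k'/M_k+L\to i\tau.$$

Finally, suppose that $h'/h\to i\tau$ in sectors. By dominated convergence, the primitive $-i\int_0^\infty h(z+is)\,ds$ is asymptotic to $h(z)/(i\tau)$. Applying this $k$ times, starting with $h=f^{(k)}$, gives (II). ∎

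**Lemma 7.** *Suppose that (II) holds. If $f$ is separated, then $f$ is an interlacing product times a rational function. In any case, $f$ has infinitely many poles.*

*Proof.* Suppose that $f$ is separated. Write $f=\psi\phi$, where $\psi$ is an interlacing product and $\phi$ has finitely many poles and finitely many non-real zeros. By Rolle's theorem $\phi'/\phi$ is separated. So
$$L-\psi'/\psi=\phi'/\phi=\psi_1R_1,$$
where $\psi_1$ is an interlacing product and $R_1$ has finitely many poles. By Proposition 5 and (2), $R_1$ is moderate. It is $O(|z|)$ in sectors, so it is rational by Lemma 4(b).

Thus $|\phi'/\phi|\le C\omega^C$ for large $z\in\mathbb H$. Integrating along the imaginary axis and then along a circular arc shows that $\phi$ is moderate. Since $\phi\sim\ell/\psi$ in sectors, $\phi$ is rational by Lemma 4(b).

If $f$ had finitely many poles, it would be separated with $\psi=1$, and hence rational. ∎

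## 5. Faces

For a real polynomial $P\not\equiv0$ of degree less than $k$, put
$$T_P=\sum_{j=0}^{k-1}(-1)^jP^{(j)}f^{(k-1-j)},\qquad\text{so that}\qquad T_P'=Pf^{(k)}.$$
The function $T_P$ is real and has the same set of poles as $f$. In case (II), replacing $f$ by $\ell$ in the sum gives a constant $c(P)$, which depends linearly on $P$. Moreover,
$$T_P-c(P)\sim(i\tau)^{k-1}Pg,\qquad T_P'\sim(i\tau)^kPg\qquad\text{in sectors}.\tag{5}$$

A *face* of $T=T_P$ is a component of $\{z\in\mathbb H:T(z)\in\mathbb C\setminus\mathbb R\}$. Each face is mapped into $\mathbb H$ or $-\mathbb H$. We use three terms.

* A face is *simple* if $T$ maps it conformally onto that half-plane.
* A face *owns* a pole $p$ if $p$ lies on its boundary.
* If (II) holds and $c(P)\notin\mathbb R$, one face contains the far part of every sector. We call it *exceptional*. In all other cases no face is exceptional.

By the local normal form of a meromorphic function, only finitely many faces meet any bounded set, and every pole in $\overline{\mathbb H}$ is owned by some face. If a face owns $p$, then all sufficiently large values in the corresponding half-plane are taken in that face near $p$.

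Consequently a face of finite degree owns finitely many poles. A simple face owns at most one pole $p$, and in that case its inverse map tends to $p$ at infinity.

**Proposition 8.** *The function $T$ maps each non-exceptional face properly, hence with finite degree, onto a half-plane. If such a face contains no zero of $T'$, it is simple.*

*Proof.* Let $\Omega$ be such a face. Let $\beta$ be the finite Blaschke product formed with the zeros of $T'$ in $\mathbb H$. Define
$$U=\log^+\frac{|\beta|\,|\operatorname{Im}T|}{2y\,|T'|}\ \text{ in }\Omega,\qquad U=0\ \text{ in }\mathbb C\setminus\Omega .$$
Where $U>0$ we have $|\operatorname{Im}T|>2y|T'|$, and so
$$\Delta U=\frac1{y^2}-\frac{|T'|^2}{(\operatorname{Im}T)^2}>0.$$

We check that $U$ vanishes near every finite boundary point of $\Omega$. At a boundary point in $\mathbb H$, either $\operatorname{Im}T\to0$ while $\beta/T'$ stays bounded, or $T$ has a pole and $T/T'\to0$. Near a real point write $T=t_0\pm\phi^n$, where $t_0\in\mathbb R$, $n\in\mathbb Z\setminus\{0\}$, and $\phi$ is a real local coordinate vanishing at the point. Since $|\sin n\theta|\le|n\sin\theta|$,
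$$\frac{|\operatorname{Im}T|}{y|T'|}\le\frac{|\operatorname{Im}\phi|}{y|\phi'|}\to1 .$$
Hence $U$ is continuous and subharmonic in $\mathbb C$.

By Proposition 5, $T/T'$ is moderate, so $U\le C\omega^C$. Also $U=o(|z|)$ in sectors. This is immediate in case (I). In case (II) it follows from (5) if $c(P)$ is real. If $c(P)$ is not real, it holds because $\Omega$ misses the far part of each sector. Lemma 4(a) now gives $U\equiv0$, that is,
$$\frac{|T'|}{|\operatorname{Im}T|}\ge\frac{|\beta|}{2y}\qquad\text{in }\Omega.\tag{6}$$

We have $|\beta|\ge1/2$ outside a compact subset of $\mathbb H$. So sets that are bounded in the metric $|\beta|\,|dz|/(2y)$ are relatively compact in $\mathbb H$.

Take $z\in\Omega$ with $T'(z)\ne0$. Extend the local inverse of $T$ to the largest possible hyperbolic disc about $T(z)$. If this disc is the whole half-plane, then $\Omega$ is simple. Otherwise continuation fails at the end of some radius. By (6), the lift of that radius stays in a compact subset of $\mathbb H$. It therefore ends at a zero $a\in\Omega$ of $T'$. By (6) again, the distance from $z$ to $a$ in our metric is at most the hyperbolic distance from $T(z)$ to $T(a)$.

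There are finitely many such points $a$. So compact subsets of the half-plane have compact preimages in $\Omega$. ∎

## 6. Pairs of primitives, and the proof of Theorem 2

Let $A=T_{P_1}$ and $B=T_{P_2}$. Put
$$\mu=B'/A'=P_2/P_1,\qquad V=(\operatorname{Im}A,\operatorname{Im}B).$$
We need two observations.

**Rays.** Let $\Omega$ be a simple face of $A$ that owns a pole $p$, and let $\zeta$ be its inverse map. Suppose that $z_0\in\Omega$ also lies in a face of $B$, and put $\sigma=\operatorname{sign}\operatorname{Im}B(z_0)$. The *ray* from $z_0$ is the path
$$\gamma(s)=\zeta(A(z_0)+\sigma s),\qquad s\ge0.$$
It lies in $\Omega$ and tends to $p$. Along it $\operatorname{Im}A$ is constant, and
$$\frac d{ds}\,\sigma\operatorname{Im}B(\gamma(s))=\operatorname{Im}\mu(\gamma(s)).$$
This gives the following rule.

**(R)** *As long as $\operatorname{Im}\mu>0$ along the ray, $|V|$ increases. If $\operatorname{Im}\mu>0$ along the whole ray, then the face of $B$ containing $z_0$ also owns $p$.*

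The same holds with $A$ and $B$ exchanged. One reverses the direction of the ray, since $\operatorname{Im}(1/\mu)<0$.

**Connectedness.** Let $G\subset\mathbb H$ be a domain in which $\operatorname{Im}\mu>0$. The Jacobian of $V$ has modulus $|A'|^2\operatorname{Im}\mu$, so $V$ has at most countably many zeros in $G$. Let $G_0$ be $G$ with these zeros and the poles removed. Then:

**(C)** *The set $G_0$ is connected and is covered by the faces of $A$ and $B$.*

**Proposition 9.**

(a) *In case (I), $f$ has finitely many poles. It has none if $f^{(k)}$ has only real zeros.*

(b) *In case (II), let $P_1,P_2$ be monic real polynomials with $\deg P_1<\deg P_2\le\min(2,k-1)$. Then $c(P_1)$ and $c(P_2)$ are not both real.*

*Proof.* In (a) take $P_1=1$ and $P_2=z$.

Suppose first that (I) holds, that $f^{(k)}$ has only real zeros, and that $p\in\overline{\mathbb H}$ is a pole. All faces of $A$ and $B$ are simple. By (R), a face that meets a face owning $p$ also owns $p$. By (C) with $G=\mathbb H$, every face owns $p$. So $A=f^{(k-1)}$ has finitely many faces, and it takes each non-real value finitely often in $\mathbb C$. Then $A$ is rational by Picard's theorem, and so is $f$. This contradiction proves the second assertion of (a).

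Now suppose that the first assertion of (a), or assertion (b), fails. Then no face of $A$ or $B$ is exceptional, and $f$ has infinitely many poles (by Lemma 7 in case (b)).

We shall find a number $\rho$, larger than the moduli of all non-real zeros of $A'$ and $B'$, and a domain $G\subset\mathbb H\cap\{|z|>\rho\}$ with these properties:

1. $\operatorname{Im}\mu>0$ in $G$, and $\overline G$ contains infinitely many poles.
2. $\operatorname{Im}\mu>0$ along every ray that starts in $G$ and lies in $|z|>\rho$.

If $\deg P_2-\deg P_1=1$, take $G=\mathbb H\cap\{|z|>\rho\}$ with $\rho$ large.

Otherwise we are in case (II), with $P_1=1$ and $\mu=P_2$ quadratic. Each sector contains finitely many poles. Replacing $f(z)$ by $f(-z)$ if necessary, we may assume that infinitely many poles satisfy $0\le\arg z<\pi/6$. Take
$$G=\{|z|>\rho,\ 0<\arg z<\pi/6\}.$$
For large $\rho$ we have $\operatorname{Im}\mu>0$ whenever $|z|>\rho$ and $0<\arg z\le\pi/3$.

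Subtract the real constants $c(P_1)$ and $c(P_2)$ from $A$ and $B$. This changes neither the faces nor $V$. By (5), in $\Sigma=\{\pi/6\le\arg z\le\pi/3\}$ we have
$$\log A=i\tau z+o(|z|),\qquad\log B=i\tau z+o(|z|),\qquad B/A\sim z^2 .$$
Since $\arg z^2\in[\pi/3,2\pi/3]$, the arguments of $A$ and $B$ cannot both be close to $\pi\mathbb Z$. Hence $\log|V|=-\tau y+o(|z|)$ in $\Sigma$.

Suppose that a ray as in property 2 reaches $\arg z=\pi/3$, first at $z_2=x_2+iy_2$. Let $z_1=x_1+iy_1$ be its last earlier point on $\arg z=\pi/6$. The ray lies in one face, so one of $\arg A$, $\arg B$ changes by less than $\pi$ between these points. Therefore, as $\rho\to\infty$,
$$x_2=(1+o(1))x_1,\qquad\text{and so}\qquad y_2=(3+o(1))y_1.$$
For large $\rho$ this gives $|V(z_2)|<|V(z_1)|$, contrary to (R). So the ray stays in $\arg z<\pi/3$, and property 2 holds.

Fix $\rho$ and $G$. Finitely many faces meet $\{|z|\le\rho\}$, and by Proposition 8 they own finitely many poles. Choose a pole $p\in\overline G$ owned by none of them. Every face owning $p$ then lies in $|z|>\rho$ and is simple. At least one of these faces meets $G$.

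By (R) and property 2, a face that meets one of these faces within $G$ also owns $p$. By (C), every face meeting $G$ owns $p$. But any other pole in $\overline G$ is owned by some face meeting $G$. That face is simple and owns two poles, a contradiction. ∎

**Proof of Theorem 2.** Let $k\geq 3$, and suppose that (II) holds. The real polynomials of degree at most two form a three-dimensional space. On it, the linear functional $P\mapsto\operatorname{Im}c(P)$ has a kernel of dimension at least two. This kernel contains two monic polynomials of different degrees, contrary to Proposition 9(b). So (I) holds, and Proposition 9(a) applies. ∎

## 7. Proofs of Theorems 3 and 1

Let $k=2$. Under the hypotheses of either theorem, Proposition 9(a) excludes (I). So (II) holds, and $f$ has infinitely many poles by Lemma 7.

Write $\ell=\ell_1+i\ell_2$ with real polynomials $\ell_1,\ell_2$. Then
$$T_P=Pf'-P'f,\qquad\operatorname{Im}c(P)=P\ell_2'-P'\ell_2 .$$
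Proposition 9(b) gives $\ell_2\not\equiv0$. This proves the first assertion of Theorem 3.

From now on all but finitely many poles are real and simple. By the *exact case* we mean the situation of Theorem 1. If $\ell_2$ is not constant, let $q$ be its zero. Put
$$F=(f-\ell_1)/\ell_2,$$
so that $F\to i$ in sectors.

### Step 1: the signs of the residues

*For all but finitely many real simple poles $p\ne q$ of $f$, the residue of $F$ at $p$ is negative. In the exact case this holds for every pole $p\neq q$.*

Take $P_1=\ell_2$, and choose a real $P_2$ of degree at most one with $P_2'\ell_2-P_2\ell_2'=1$. Then $\mu=P_2/\ell_2$ is a real Möbius map with $\mu'=1/\ell_2^2$, so $\operatorname{Im}\mu>0$ in $\mathbb H$. Also $\operatorname{Im}c(P_1)=0$ and $\operatorname{Im}c(P_2)=-1$.

Call a face *allowed* if it is a face of $A$, or a face of $B$ on which $\operatorname{Im}B>0$. Allowed faces are not exceptional. By Proposition 8, for all but finitely many $p$, every allowed face owning $p$ is simple. In the exact case this is true for every $p$.

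Fix such a $p$, and suppose that the residue $\kappa$ of $F$ at $p$ is positive. The function
$$B-\mu(p)A=\frac{(z-p)f'-f}{\ell_2(p)}$$
has a simple pole at $p$ with residue $-2\kappa$. Hence
$$\operatorname{Im}B-\mu(p)\operatorname{Im}A>0\qquad\text{in }\mathbb H\text{ near }p.\tag{7}$$

Let $\mathcal U$ be the union of the allowed faces owning $p$. It is open and non-empty. By (R), every allowed face meeting $\mathcal U$ is contained in $\mathcal U$.

Take $G=\mathbb H$, and suppose that $z_1\in G_0$ is a boundary point of $\mathcal U$. Then $z_1$ lies in no allowed face, so $\operatorname{Im}A(z_1)=0$ and $\operatorname{Im}B(z_1)<0$. At a nearby point $z_0\in\mathcal U$, both $\operatorname{Im}B$ and the left side of (7) are negative. Thus $z_0$ lies in a face of $A$ owning $p$. Along the ray from $z_0$ the left side of (7) decreases. Since the ray tends to $p$, this contradicts (7).

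By (C), $\mathcal U=G_0$. So every face of $A$ is simple and owns $p$. Then $p$ is the only pole in $\overline{\mathbb H}$, a contradiction.

### Step 2: partial fractions

By Step 1, the residues of $f$ at consecutive real poles have the same sign, with finitely many exceptions. So $f$ is separated. Lemma 7 and (2) give
$$|f|^{\pm1}\le C\omega^C\quad\text{in $\mathbb H$, outside a compact subset of }\mathbb H.\tag{8}$$

Let $p_n$, in increasing order, be the real simple poles of $f$ other than $q$ at which $F$ has a negative residue $-c_n$. Let $R_0$ be the sum of the principal parts of $F$ at its finitely many other poles, and put $F_0=F-R_0$.

Extend $\max(-\operatorname{Im}F_0,0)$ from $\mathbb H$ to $\mathbb C$ by zero. The result is continuous and subharmonic. By (8) and the limit $F_0\to i$, it satisfies the hypotheses of Lemma 4(a). Hence $\operatorname{Im}F_0\ge0$ in $\mathbb H$. The Nevanlinna representation gives
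$$F_0(z)=\alpha+\sum_nc_n\left(\frac1{p_n-z}-\frac{p_n}{1+p_n^2}\right),\qquad\alpha\in\mathbb R .$$
There is no linear term, because $F_0(iy)\to i$. This limit also gives $\sum c_n=\infty$, since $y\operatorname{Im}F_0(iy)\le\sum c_n$.

Put $S=\ell_2^3f''$. Then $S'=\ell_2^2(\ell_2f)'''=\ell_2^2(\ell_2^2F)'''$, that is,
$$S'=\ell_2^2\left(6\sum_n\frac{c_n\ell_2(p_n)^2}{(p_n-z)^4}+(\ell_2^2R_0)'''\right).\tag{9}$$
The last term is $O(z^{-4})$. By Fatou's lemma, $x^4$ times the series tends to $+\infty$ as $x\to\pm\infty$. So the bracket is positive for large real $x\neq p_n$. In the exact case $\ell_2^2R_0$ is a polynomial of degree at most one, so the bracket is positive for all real $x\neq p_n$.

Consequently, with finitely many exceptions, $S$ increases from $-\infty$ to $+\infty$ on $(p_n,p_{n+1})$ and has exactly one zero $a_n$ there, which is simple. It has only finitely many other zeros. Let $\chi$ be the interlacing product formed from these intervals $[p_n,a_n]$.

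### Step 3: end of the proof of Theorem 3

We have $g=\ell_2(F-i)$ and $g^*=f-\ell^*=\ell_2(F+i)$. Consider the real meromorphic function
$$Y=\frac{\chi\,gg^*}{\ell_2f''}=\frac{\chi\,\ell_2^2\,gg^*}{S}.$$
By Step 2 it has finitely many poles. It is moderate by (2), (8) and Proposition 5, since $1/f''=(f/f'')/f$. In sectors, $g/f''\to-1/\tau^2$ and $g^*/\ell_2\to2i$. So
$$Y\sim-2i\chi/\tau^2=O(|z|)\qquad\text{in sectors}.\tag{10}$$
By Lemma 4(b), $Y$ is rational.

It follows that $gg^*$ has finitely many non-real zeros, and that $1/(gg^*)=\chi/(Y\ell_2f'')$ is moderate. The function
$$\Theta=\frac g{g^*}=\frac{F-i}{F+i}$$
has modulus one on $\mathbb R$ and equals one at the poles of $f$. So it has finitely many zeros and poles. Thus
$$\frac{\Theta'}{i\Theta}=\frac{2\ell_2^2F'}{gg^*}$$
is real meromorphic with finitely many poles. It is moderate, because $f$ and $f'=Lf$ are. It tends to $\tau$ in sectors, so it is rational by Lemma 4(b).

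Therefore $\Theta=Re^{i\tau z}$, with $R$ rational and $|R|=1$ on $\mathbb R$. Solving $f-\ell=\Theta(f-\ell^*)$ gives (1). ∎

### Step 4: proof of Theorem 1

By (1), the poles are unbounded in both directions. In the exact case, (9) shows that every interval $(p_n,p_{n+1})$ contains exactly one zero $a_n$ of $S$. This zero is simple unless $a_n=q$, in which case it is triple. The function $S$ has no other zeros. Form $\chi$ from all the intervals $[p_n,a_n]$.

We claim that $Y$ is entire and has the same zeros as $gg^*$, with multiplicities. It is finite and non-zero at each $p_n$. The factor $\chi\ell_2^2/S$ is finite and non-zero at all other points, except possibly $q$. At $q$ there are two cases.

* If $f$ is regular at $q$, then $S(q)=0$. So $q$ is one of the $a_n$, and $\chi\ell_2^2/S$ is finite and non-zero at $q$.
* If $f$ has a pole at $q$, then $S$, $\chi$ and $\ell_2^2gg^*$ are all finite and non-zero at $q$.

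This proves the claim.

By (10), $Y$ is a real polynomial of degree at most one. Real zeros of $gg^*$ have even multiplicity, so $Y$ is constant. Thus $g$ has no zeros, $R$ is a constant $e^{i\theta}$, and
$$F=i\,\frac{1+\Theta}{1-\Theta}=-\cot\frac{\tau z+\theta}2 .$$

If $\ell_2$ is constant, then $f=\ell_1+\ell_2F$ belongs to the first family. Otherwise $g=\ell_2(F-i)$ does not vanish at $q$, so $F$ has a pole at $q$. Then $F=-\cot(\tau(z-q)/2)$, and $f$ belongs to the second family.

Finally, for the second family put $u=az+b$. Then $f'$ is a non-zero constant multiple of
$$\frac{\sin u\cos u+D_1\sin^2u-u}{\sin^2u},\qquad D_1\in\mathbb R.$$
The numerator has finitely many real zeros. It is of exponential type and grows exponentially in both imaginary directions, so it is not a polynomial times an exponential. By Hadamard's theorem it has infinitely many zeros. Hence $f'$ has infinitely many non-real zeros. ∎
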